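# Dominance of simultaneous word maps in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breuillard, Green, Guralnick and Tao asked for which pairs of words the double word map $G^2\to G^2$ on a semisimple group is dominant. They observed that it is not dominant if both words lie in a subgroup generated by two conjugate elements. We prove that for complex simple groups of sufficiently large rank this is the only obstruction. We prove the corresponding theorem for any number of words in any number of letters.

## 1. Introduction

Let $F$ be free on $x_1,\dots,x_r$. A tuple $w=(w_1,\dots,w_k)\in F^k$ defines a morphism $w_G:G^r\to G^k$ for every algebraic group $G$. We work over $\mathbb C$. Simple algebraic groups are connected and may have finite centre.

**Previous results.** For $k=1$, Borel [Bo] proved that $w_G$ is dominant whenever $w\ne1$ and $G$ is semisimple. Breuillard, Green, Guralnick and Tao [BGGT] proved that the generic values of two noncommuting words generate a Zariski-dense subgroup. In their Problem 2 they asked for a characterization of the dominant pairs, and noted the obstruction above. Bou-Rabee and Larsen [BL] proved dominance when $w_1$ is the orientable surface relator of genus at least two and $w_2$ lies outside its normal closure. Jaikin-Zapirain [JZ] solved an $L^2$-analogue, in which the regular representation of $F$ replaces the adjoint representation of $G$. His criterion does not see the conjugacy obstruction. I know of no earlier general criterion for dominance with $k\ge2$.

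**Theorem 1.1.** *A pair $(w_1,w_2)$ defines a dominant map on every simple group of sufficiently large rank if and only if $w_1,w_2$ do not lie in a subgroup generated by two conjugate elements of $F$.*

Call $w\in F^k$ **obstructed** if there are a subgroup $J\le F$ of rank at most $k-1$ and elements $v\in J$, $t\in F$ such that
$$w_1,\dots,w_k\in\langle J,\;tvt^{-1}\rangle .$$
For $k=1$ this says $w_1=1$. For $k=2$ it is the obstruction in Theorem 1.1.

**Theorem 1.2.** *The following are equivalent.*

1. *$w$ is not obstructed.*
2. *$w_G$ is dominant for some nontrivial connected semisimple $G$.*
3. *There is $n_0(w)$ such that $w_G$ is dominant for every simple $G$ of rank at least $n_0(w)$.*

Clearly (3) implies (2). If $w$ is obstructed, then $w_G$ factors through the set of $(g_1,\dots,g_k)$ with $g_k$ conjugate to $v(g_1,\dots,g_{k-1})$. This set has dimension less than $k\dim G$, so (2) implies (1). The content of the theorem is that (1) implies (3).

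The restriction on the rank cannot be dropped (Section 9). We do not classify the dominant tuples for a fixed $G$, and we do not know whether $n_0$ can be chosen independently of $w$.

**Method.** The cokernel of $dw_G$ is dual to $H_1(F,M\otimes\mathfrak g)$ for a certain $\mathbb C[F]$-module $M$. A vanishing theorem for tensor products (Section 3) reduces us to two kinds of modules (Section 4). For these we let the rank of $G$ grow and show that the homology is forced down to zero (Sections 5–8). Our use of sheaves on trees and of leading terms follows ideas of Friedman [Fr] and Mineyev [Mi]. The passage from submodules to subgroups is inspired by [JZ].

## 2. Modules over the free group algebra

Assume $r\ge2$ and put $R=\mathbb C[F]$. Modules are left $R$-modules. Tensor products are over $\mathbb C$, with the diagonal action. We write $\operatorname{Hom}$ for module maps, $\operatorname{Lin}$ for linear maps, and $\operatorname{End}W=\operatorname{Lin}(W,W)$. The *support in $U$* of a tensor in $U\otimes U'$ is the smallest subspace $U_0$ such that the tensor lies in $U_0\otimes U'$.

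### Homology

The groups $H_1(U)$ and $H_0(U)$ are the kernel and cokernel of
$$\partial:U^r\to U,\qquad \partial z=\sum_i(x_iz_i-z_i).$$
Elements of $H_1$ are called cycles. The functor $H_1$ is left exact.

Let $*$ be the linear anti-involution $g\mapsto g^{-1}$ of $R$; on matrices it includes transposition. Submodules of free modules are free. So a finitely presented $M$ is the cokernel of an injection $R^a\to R^b$, which we write as right multiplication by $A^*$. Naturally in $U$:

* $H_1(M\otimes U)$ and $H_0(M\otimes U)$ are the kernel and cokernel of $A:U^a\to U^b$;
* $\operatorname{Hom}(M,U)$ and $\operatorname{Ext}^1(M,U)$ are the kernel and cokernel of $A^*:U^b\to U^a$.

For finite-dimensional $U$, the space $\operatorname{Ext}^j(M,U^*)$ is dual to $H_j(M\otimes U)$.

Let $M^\vee$ be the cokernel of right multiplication by $A$, so that $H_1(M\otimes U)=\operatorname{Hom}(M^\vee,U)$. The identity of $M^\vee$ gives a cycle $c\in H_1(M\otimes M^\vee)$. Let $M_i$ be the support of $c_i$ in $M$. These finite-dimensional spaces have three properties.

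* **(C1)** Every cycle in $M\otimes U$ is $(1\otimes f)c$ for some $f:M^\vee\to U$. So its $i$th component lies in $M_i\otimes U$.
* **(C2)** Every homomorphism $f:M\to M\otimes U$ maps $M_i$ into $M_i\otimes U$. (Apply (C1) to $(f\otimes1)c$.)
* **(C3)** Each of the $2r$ spaces $M_i,\ x_iM_i$ lies in the sum of the others, because $\partial c=0$.

A finite-dimensional subspace $P\subset M$ is *presenting* if every linear map $f:P\to U$ satisfying $f(x_ip)=x_if(p)$ whenever $p,x_ip\in P$ extends to a homomorphism. Every finite subset of $M$ lies in such a subspace: take the span of the translates of the generators by a large ball in $F$. Extending the partially defined maps $x_i$ to automorphisms of $P$ gives a finite-dimensional quotient of $M$ into which $P$ injects.

For $v\in U^r$, let $U_v=U\oplus\mathbb C$ with action $x_i(e,s)=(x_i(e+sv_i),s)$. Every extension of the trivial module $\mathbb C$ by $U$ has this form.

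### The free field

We use the following standard facts [Co, Le]. The ring $R$ is a free ideal ring (fir). A square matrix is *full* if it does not factor through a free module of smaller rank. Inverting all full matrices gives a division ring $D\supset R$. The rank over $D$ of a matrix over $R$ is the least rank of a free $R$-module through which it factors. We have $D\otimes_RD=D$ and $\operatorname{Tor}_1^R(D,D)=0$. The map $*$ extends to $D$, and identifies $H_j(U\otimes D)$ with $\operatorname{Tor}_j^R(D,U)$. Finally, $D$ embeds in the Malcev–Neumann division ring $\mathbb C((F))$ of a bi-invariant order on $F$.

Call a module

* *nonnegative* if $H_1(U\otimes D)=0$;
* *torsion* if it is finitely generated and $H_0(U\otimes D)=H_1(U\otimes D)=0$;
* *torsion-free* if it is a finitely generated submodule of some $D^n$.

Submodules of nonnegative modules are nonnegative, and $D$ and $D/R$ are nonnegative. The image of a torsion module in a nonnegative module is torsion. A finitely generated nonnegative module is finitely presented, and has a torsion submodule with torsion-free quotient [JZ, §§2–3].

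Torsion modules are exactly those presented by full matrices. Over any fir they form an abelian category of finite length, with the usual kernels and cokernels [Co, Ch. 3]. A *simple* torsion module means a simple object of this category. For such an $M$ we have $\operatorname{Hom}(M,M)=\mathbb C$, since this is a division algebra of countable dimension. The functor $M\mapsto M^\vee$ is a duality on torsion modules.

If $M$ is torsion, the $M_i$ generate $M$. Indeed, if they generate $M'$, then (C1) gives $H_1(M'\otimes M^\vee)=H_1(M\otimes M^\vee)$. That is, $\operatorname{Hom}(M,M')=\operatorname{Hom}(M,M)$.

**Lemma 2.1.** *Let $Q$ be any module and let $T$ be nonnegative.*

(a) *$Q\otimes D$ embeds in a left $D$-vector space. Hence $T\otimes Q$ is nonnegative, and tensoring with a finite-dimensional module preserves torsion modules and torsion-free modules.*

(b) *No nonzero finite-dimensional subspace of $T$ is invariant under a nonabelian subgroup of $F$.*

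*Proof.* (a) Embed $Q\otimes D$ in the space $Q((F))$ of series with well-ordered support. The map $\sum q_gg\mapsto\sum(g^{-1}q_g)g$ turns the diagonal action into left translation, which extends to an action of $\mathbb C((F))$. The consequences follow; for torsion modules, note that tensoring with a finite-dimensional module keeps a presentation square.

(b) Suppose $T_0$ is invariant under a subgroup $L$ of rank two. Since $\operatorname{Ind}_L^F\mathbb C((L))\subset\mathbb C((F))$, Shapiro's lemma gives $H_1(L,T_0\otimes\mathbb C((L)))=0$. This is the kernel of a right $\mathbb C((L))$-linear map from dimension $2\dim T_0$ to dimension $\dim T_0$. So $T_0=0$. ∎

### Generic representations

Put $X_n=\operatorname{Hom}(F,\mathrm{GL}_n)$. A statement holds for *large generic $W$* if, for every sufficiently large $n$, it holds on a dense open subset of $X_n$. *Very general* means outside countably many proper closed subsets.

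A full matrix is invertible on large generic $W$ ([Am]; see [DM] for all large dimensions). Thus finitely many elements $d\in D$ can be evaluated to matrices $d(W)$, preserving any given finite set of ring identities. In particular, $H_1(U\otimes W)=0$ for large generic $W$ if $U$ is finitely generated and nonnegative.

**Lemma 2.2.** *Fix a constant $C$.*

(a) *Let $\Phi_c$ be a linear map on a finite-dimensional space $\mathcal U$, depending linearly on $c$ in a finite-dimensional space $\mathcal C$. For generic $u\in\mathcal U$, every $c\neq0$ with $\Phi_c(u)=0$ has $\operatorname{rank}\Phi_c<\dim\mathcal C$.*

(b) *Let $D_0\subset D$ be finite-dimensional. For large generic $W$, every nonzero $d\in D_0$ has $\operatorname{rank}d(W)>C$.*

(c) *Let $U$ be torsion-free and $U_0\subset U$ finite-dimensional. For large generic $W$ and every nonzero $y\in U_0$, the map $W\to H_0(U\otimes W)$, $e\mapsto[y\otimes e]$, has rank $>C$. Moreover, some homomorphism $U\to W$ is injective on $U_0$.*

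*Proof.* (a) The pairs $([c],u)$ with $\Phi_c(u)=0$ and $\operatorname{rank}\Phi_c\ge\dim\mathcal C$ form a set of dimension less than $\dim\mathcal U$.

(b) Evaluation is injective on $D_0$ for a suitable finite direct sum $W_1$. The condition is open, and it holds at $W_1^{C+1}\oplus W_2$ for large generic $W_2$.

(c) A homomorphism $f:U\to D$ induces, for large generic $W$, a map
$$\hat f:H_0(U\otimes W)\to W,\qquad [y\otimes e]\mapsto f(y)^*(W)\,e.\tag{2.1}$$
Apply (b) to the coordinates of an embedding $U\subset D^n$. For the last claim, apply the first to $W^*$, and use (a) and $\operatorname{Hom}(U,W)=H_0(U\otimes W^*)^*$. ∎

## 3. Tensor products of torsion modules

Call a module *aperiodic* if no nontrivial element of $F$ has an eigenvector in it.

Let $\mathbb K\supset\mathbb C$ be a field on which $F$ acts, fixing $\mathbb C$. The skew group ring $\mathbb K*F$ is a fir, being a coproduct over $\mathbb K$ of skew Laurent polynomial rings [Be]. If $S$ is torsion, then $S_{\mathbb K}=S\otimes\mathbb K$ is a torsion $\mathbb K*F$-module, because its presentation matrix is invertible over $\mathbb C((F))\subset\mathbb K((F))$.

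**Lemma 3.1.** *Let $F\to G$ be a homomorphism to a connected algebraic group, and let $F$ act on $\mathbb K=\mathbb C(G)$ by left translation. If $S$ is a simple torsion module, then $S_{\mathbb K}$ is semisimple.*

*Proof.* Right translation by $G$ commutes with $F$, so it preserves the socle of $S_{\mathbb K}$. Since $\mathbb K^G=\mathbb C$, the socle is $S'\otimes\mathbb K$ for a nonzero submodule $S'\subset S$. This submodule is finitely generated, hence finitely presented. Its presentation is square because $S'_{\mathbb K}$ is torsion. So $S'$ is torsion and equals $S$. ∎

**Lemma 3.2.** *Let $S$ be an aperiodic torsion module, $\mathbb K$ any field with $F$-action as above, and $f$ an endomorphism of $S_{\mathbb K}$. By (C2), $f$ preserves each $S_i\otimes\mathbb K$. Every monic irreducible factor $\mathfrak p\in\mathbb K[t]$ of its characteristic polynomial on one of these spaces has nonabelian stabilizer in $F$.*

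*Proof.* Attach the space $gS_i\otimes\mathbb K$ to the edge of the Cayley tree joining $g$ and $gx_i^{-1}$. Let $\mathcal T$ be the union of the edges whose space has a nonzero $\mathfrak p$-primary component under $f$. By (C3), at each vertex each primary component lies in the sum of the others. So $\mathcal T$ has no leaves.

An edge belongs to $\mathcal T$ exactly when $g^{-1}\mathfrak p$ divides the characteristic polynomial on $S_i\otimes\mathbb K$. So $\mathcal T$ is finite modulo $L=\operatorname{Stab}(\mathfrak p)$.

If $L$ is abelian, it follows that $L=\langle g\rangle\ne1$ and that $\mathcal T$ is the axis of $g$. The primary components along the axis then all coincide. Hence the corresponding subspaces of $S$ have nonzero intersection. This intersection is finite-dimensional and $g$-invariant, contradicting aperiodicity. ∎

**Proposition 3.3.** *If $S$ is a simple aperiodic torsion module and $T,Q$ are nonnegative, then $\operatorname{Hom}(S,T\otimes Q)=0$.*

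*Proof.* We may assume $T,Q$ finitely generated. If either is torsion-free, then $T\otimes Q$ embeds in a $D$-vector space and the claim is clear. By left exactness we may therefore assume that both are simple torsion modules.

Suppose $z:S\to T\otimes Q$ is nonzero. Choose a finite-dimensional quotient $V$ of $Q$ in which $z$ survives. Embed $V$ in $\mathbb K=\mathbb C(\mathrm{GL}(V))$ by matrix coefficients. We obtain a nonzero map $\bar z:S_{\mathbb K}\to T_{\mathbb K}$. By Lemma 3.1 there is $y:T_{\mathbb K}\to S_{\mathbb K}$ such that $y\bar z$ is a nonzero idempotent.

Let $\mathbb L$ be the fraction field of $\mathbb K\otimes\operatorname{Sym}Q$. The composite
$$S\xrightarrow{\ z\ }T\otimes Q\xrightarrow{\ y\otimes1\ }S\otimes\mathbb K\otimes Q$$
extends to an endomorphism $f$ of $S_{\mathbb L}$. Its matrices on the $S_i$ have entries in $\mathbb K\otimes Q$ and specialize to those of $y\bar z$. Since the $S_i$ generate $S$, one of these matrices is not nilpotent.

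Let $\mathfrak p\ne t$ be a monic irreducible factor of its characteristic polynomial, of degree $n$. By Gauss's lemma and homogeneity, $\mathfrak p(0)$ is a nonzero element of $\mathbb K\otimes\operatorname{Sym}^nQ$. By Lemma 3.2 it is fixed by a nonabelian subgroup. Its support in one tensor factor $Q$ contradicts Lemma 2.1(b). ∎

Call a finitely generated nonnegative module $M$ *tame* if $H_1(M\otimes T\otimes Q)=0$ for all nonnegative $T,Q$. Torsion-free modules are tame by Lemma 2.1(a).

**Corollary 3.4.** *If $M$ is a simple aperiodic torsion module, then so is $M^\vee$, and both are tame.*

*Proof.* An eigenvector in $M^\vee$ gives, by duality, a nonzero map from $M$ to a torsion module $T=R/R(g-\lambda)$ with $g\neq1$. But $T$ embeds diagonally in $T\otimes\mathbb C[F/\langle g\rangle]$, contradicting Proposition 3.3. Tameness is Proposition 3.3 applied to the dual. ∎

**Proposition 3.5.** *Let $M$ be a simple aperiodic torsion module. Let $V\in X_n$ be very general with $n$ large, and let $v\in V^r$ be generic. Then every nonzero torsion submodule of $M\otimes V_v^*$ contains the submodule $M\otimes\mathbb C$.*

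*Proof.* It suffices to show that $M\otimes V^*$ is simple and that
$$0\to M\to M\otimes V_v^*\to M\otimes V^*\to0$$
does not split.

*Simplicity.* Put $W=V^*$. After twisting by a character, $F$ maps to $G=\mathrm{SL}(W)$. By [BGGT] we may assume that every nonabelian subgroup of $F$ has dense image.

Let $\mathbb K=\mathbb C(G)$ and let $\mathcal B$ be the endomorphism ring of $M_{\mathbb K}$. By Lemma 3.1, $\mathcal B$ is semisimple. It acts faithfully on $\bigoplus M_i\otimes\mathbb K$, and by Lemma 3.2 all characteristic polynomials lie in $\mathbb C[t]$. So $\mathcal B=\prod\operatorname{Mat}_{n_j}(\mathbb C)$ with $\sum n_j\le\sum\dim M_i$.

For large $n$, the group $G$ acts trivially on a space of this bounded dimension, since its alternating subgroup $A_n$ does. Hence $\mathcal B=\mathcal B^G=\mathbb C$, and $M_{\mathbb K}$ is simple.

The $F$-invariant maps $G\to W$, $\gamma\mapsto\gamma e$, identify $(M\otimes W)_{\mathbb K}$ with $M_{\mathbb K}\otimes\widetilde W$, where $F$ acts trivially and $G$ irreducibly on $\widetilde W$. A torsion submodule of $M\otimes W$ thus corresponds to a $G$-invariant subspace of $\widetilde W$. So $M\otimes W$ is simple.

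*Nonsplitting.* Let $Q\subset M^\vee\otimes M$ be generated by the spaces $(M^\vee)_i\otimes M_i$. For torsion $S$, tameness gives
$$\operatorname{Hom}(S,Q)\subset H_1(S^\vee\otimes M^\vee\otimes M)=0.$$
So $Q$ is torsion-free. The identity of $M$ is a nonzero cycle $c\in H_1(M^\vee\otimes M)$. A splitting would lift it to a cycle in $M^\vee\otimes M\otimes V_v$, which lies in $Q\otimes V_v$ by (C1). This forces $\sum[c_i\otimes v_i]=0$ in $H_0(Q\otimes V)$. By Lemma 2.2(c) that fails for generic $v$. ∎

## 4. Reduction to a vanishing theorem

Sections 5–8 prove the following.

**Theorem 4.1.** *Let $M$ be a finitely presented module defined over $\mathbb Q$. Suppose that either*

(I) *$M$ is torsion-free, or*

(II) *$M$ is a simple aperiodic torsion module and $M\not\cong M^\vee$.*

*Then for every simple $G$ of large rank there is $\rho:F\to G$ with $H_1(M\otimes\mathfrak g_{\operatorname{Ad}\rho})=0$.*

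For a finitely generated subgroup $H\le F$ put
$$M_H=\ker(\mathbb C[F/H]\to\mathbb C)=I_F/RI_H,$$
where $I$ denotes the augmentation ideal. The module $RI_H$ is free of rank $\operatorname{rk}H$. The differential of restriction $\operatorname{Hom}(F,G)\to\operatorname{Hom}(H,G)$ is the map $\operatorname{Hom}(I_F,\mathfrak g)\to\operatorname{Hom}(RI_H,\mathfrak g)$. Its cokernel is $\operatorname{Ext}^1(M_H,\mathfrak g)=H_1(M_H\otimes\mathfrak g)^*$. So restriction is dominant in large rank whenever Theorem 4.1 applies to $M_H$.

We use three known results.

* **Jaikin-Zapirain [JZ].** If no overgroup of $H$ has smaller rank, then $M_H$ is nonnegative. If every proper overgroup has larger rank, then $M_H$ is torsion-free.
* **Takahasi [Ta].** There are only finitely many overgroups $L$ of $H$ such that $H$ lies in no proper free factor of $L$.
* **The dependence theorem** (Baumslag, Louder; see [LW, §1.2]). Let $H\le L$ be free groups of the same finite rank. If $L=\langle H,c\rangle$ and $c^e$, $e\ge2$, generates a maximal cyclic subgroup of $H$, then $c^e$ is primitive in $H$. If $L=\langle H,t\rangle$, and $v$ and $v'=tvt^{-1}$ generate nonconjugate maximal cyclic subgroups of $H$, then, after possibly exchanging them, $H=J*\langle v'\rangle$ with $v$ conjugate into $J$.

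**Lemma 4.2.** *Let $H<F$ be a proper malnormal subgroup of rank $r$. Suppose every subgroup strictly between them has rank greater than $r$. Then $M=M_H$ satisfies (II).*

*Proof.* The module $M$ is nonnegative with a square presentation, hence torsion. If $g\ne1$ had an eigenvector in $M$, a power of $g$ would fix two points of $F/H$. This contradicts malnormality, so $M$ is aperiodic.

Malnormality also makes $M$ a free $\mathbb C[H]$-module. Therefore
$$\operatorname{Hom}(M^\vee,M)=H_1(M\otimes M)\subset H_1(\mathbb C[F/H]\otimes M)=H_1(H,M)=0.$$

Let $S\subset M$ be a simple torsion submodule and put $Q=\mathbb C[F/H]/S$. The diagonal of $F/H$ induces a map $\mathbb C[F/H]\to Q\otimes Q$. The image of $S$ is killed by the augmentation in each factor, so it lies in $(M/S)\otimes(M/S)$. By Proposition 3.3 it is zero.

Thus $Q$ is a quotient coalgebra of $\mathbb C[F/H]$. Distinct group-like elements of a coalgebra are linearly independent, so $Q=\mathbb C[F/H']$ for some $H'\supsetneq H$. Since $M_{H'}=M/S$ is torsion, $H'$ has rank $r$. Hence $H'=F$ and $S=M$. ∎

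*Proof of Theorem 1.2 from Theorem 4.1.* Let $w$ be unobstructed. Every subgroup containing $H^{(0)}=\langle w_1,\dots,w_k\rangle$ has rank at least $k$. In particular the $w_i$ are a basis of $H^{(0)}$, and $w_G$ is the restriction map. By Takahasi's theorem there are finitely many overgroups of rank $k$. Take a maximal chain of them,
$$H^{(0)}<H^{(1)}<\dots<H^{(s)}\le F.$$
It suffices to prove that restriction is dominant at each step. If $H^{(s)}\ne F$, the last step falls under (I).

Consider consecutive terms $H<L$. If $H$ is malnormal in $L$, Lemma 4.2 applies with $L$ in place of $F$. Otherwise, note that every $t\in L\setminus H$ with $H\cap tHt^{-1}\ne1$ satisfies $\langle H,t\rangle=L$. Indeed, these $k+1$ generators satisfy a nontrivial relation, so they generate a group of rank at most $k$.

Suppose some $c\in L\setminus H$ has a nontrivial power in $H$. Take $c$ not to be a proper power, and write $H\cap\langle c\rangle=\langle c^e\rangle$. The dependence theorem gives $H=J*\langle c^e\rangle$, so $L=J*\langle c\rangle$. Restriction is dominant because the $e$th power map is.

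In the remaining case there are $v,v'\in H$, not proper powers in $L$, with $v'=tvt^{-1}$ and $t\notin H$. The subgroups $\langle v\rangle$ and $\langle v'\rangle$ are not conjugate in $H$, since $\langle v\rangle$ is self-normalizing in $L$. The dependence theorem now shows that $w$ is obstructed, a contradiction. ∎

## 5. A rigidity statement

In this section $M$ is tame. Fix a presenting subspace $P$ containing the $M_i$, with basis $m_1,\dots,m_d$. Write cycles in $M\otimes\operatorname{End}W$ as $\psi_i=\sum_jm_j\otimes\psi_{ij}$. The cycles $z\otimes1$ with $z\in H_1(M)$ are called *scalar*.

**Lemma 5.1.** *Fix $C$. For large generic $W$, a cycle $\psi$ with $\operatorname{rank}\psi_{ij}\le C$ for all $i,j$ is zero.*

*Proof.* For a subspace $I$ put $I_i=I\cap x_i^{-1}I$. For large generic $W$, every subspace $I$ of $W$ or $W^*$ of dimension at most $2rdC$ satisfies
$$\sum_i\dim I_i\le\dim I.\tag{5.1}$$
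Indeed, let $n=\dim W$ and $c=\dim I$. For fixed $I$, the condition $\dim I_i\ge c_i$ has codimension at least $c_i(n-2c)$. The subspace $I$ has at most $cn$ parameters, and $(c+1)(n-2c)>cn$ for large $n$.

For such $I$, let $U(I)$ be the module generated by a copy of $I$, with relations $x_i[e]=[x_ie]$ for $e\in I_i$. We claim it is nonnegative. It suffices to show that $\partial:\bigoplus I_i\otimes D\to I\otimes D$ is injective.

Let $z\ne0$ be in the kernel, and let $\varrho$ be the sum of the ranks of the tensors $z_i$. Let $I'\subset I$ and $J\subset D$ be the sums of the supports of the $2r$ tensors $z_i,x_iz_i$. The equation $\partial z=0$ says that a $\dim I'\times2\varrho$ matrix of full row rank annihilates a $2\varrho\times\dim J$ matrix of full column rank. So $\dim I'+\dim J\le2\varrho$.

By (5.1), $\dim I'\ge\varrho$. The leading group elements of the nonzero series in $J\subset\mathbb C((F))$ form a set of $\dim J$ vertices of the Cayley tree. This set spans at least $\varrho$ edges, so $\dim J>\varrho$. This contradiction proves the claim.

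Now choose $I\subset W$ and $\check I\subset W^*$, of dimension at most $2rdC$, with all $\psi_i,x_i\psi_i$ in $M\otimes I\otimes\check I$. Then $\psi$ lifts to a cycle in $M\otimes U(I)\otimes U(\check I)$, which vanishes by tameness. ∎

**Lemma 5.2.** *Let $D^{\rm ad}$ denote $D$ with the conjugation action. Every cycle in $M\otimes D^{\rm ad}$ is scalar.*

*Proof.* Put $\bar D=D/R$. We have $\bar D\otimes_RD=\operatorname{Tor}_1^R(\bar D,D)=0$. Hence, as bimodules,
$$\bar D\cong\operatorname{Tor}_1^R(\bar D,\bar D)\subset(\bar D\otimes\bar D)^r.$$
Applying $*$ to the second factor embeds $\bar D^{\rm ad}$ in $r$ copies of a tensor product of nonnegative modules. By tameness, every cycle lies in $M\otimes R^{\rm ad}$.

The module $R^{\rm ad}$ is the direct sum of $\mathbb C$ and modules $\mathbb C[F/\langle g\rangle]$ with $g\ne1$. Each of the latter is torsion and embeds in its tensor square, so it contributes nothing. ∎

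A *test datum* consists of finite-dimensional modules $V\subset V'$, a subspace $\Lambda\subset V'^*$, and a torsion-free submodule $Y\subset M\otimes V'^*$ containing $P\otimes\Lambda$. We require that, for some finite-dimensional module $W_0\neq0$,
$$H_1(Y\otimes W_0)=0\quad\text{and}\quad P\otimes W_0\to\operatorname{Lin}\big(\Lambda,H_0(Y\otimes W_0)\big)\text{ is injective}.\tag{5.2}$$

Let $\psi\in H_1(M\otimes\operatorname{End}W)$ and $\theta\in H_1(Y\otimes V)$. View $\theta_i$ as an element of $M\otimes\operatorname{Lin}(V',V)$. For $u_i\in\Lambda\otimes W\subset\operatorname{Lin}(V',W)$ put
$$\Phi_{\psi,\theta}(u)=\sum_i[\psi_iu_i-u_i\theta_i]\in H_0(Y\otimes W).$$

This map arises as follows. Let $x_i$ act on $E'=W\oplus V'$ by $x_i(1+u_i)$, and let $E=W\oplus V\subset E'$. If $\left(\begin{smallmatrix}\psi&\xi\\0&\theta\end{smallmatrix}\right)$ is a cycle in $M\otimes\operatorname{Lin}(E',E)$, then $\psi$ and $\theta$ are cycles, and
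$$\partial\xi=\sum_ix_i(\psi_iu_i-u_i\theta_i).\tag{5.3}$$

**Proposition 5.3.** *Fix a test datum and a constant $C$. For large generic $W$, if $\operatorname{rank}\Phi_{\psi,\theta}\le C$, then there is $z\in H_1(M)$ with*
$$\psi=z\otimes1,\qquad \lambda\theta_i=z_i\otimes\lambda\quad\text{for all }\lambda\in\Lambda\text{ and all }i.$$

*Proof.* Let $\lambda_1,\dots,\lambda_n$ be a basis of $\Lambda$ and put $y_j=(m_j\otimes\lambda_s)_s\in Y^n$. Augment the matrix $A$ of $Y^n$ by columns representing the $y_j$. By (5.2), the result is injective when evaluated on $W_0$. So it does not factor through fewer columns, and it is injective over $D$.

Hence the $y_j$ are linearly independent in $D\otimes_RY^n$. There are therefore homomorphisms $f_{ls}:Y\to D$ with
$$\sum_sf_{ls}(m_j\otimes\lambda_s)=\delta_{lj}.$$

Evaluate $\Phi_{\psi,\theta}$ on $\lambda_s\otimes e$ in the $i$th slot, apply the map $\hat f_{ls}$ of (2.1), and sum over $s$. The result is $(\psi_{il}-q_{il}(W))e$, where
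$$q_{il}=\sum_sf_{ls}(\lambda_s\theta_i)^*\in D.$$
So $\psi_{il}-q_{il}(W)$ has rank at most $nC$.

Put $q_i=\sum_lm_l\otimes q_{il}\in M\otimes D^{\rm ad}$. The coefficients of $\partial q$ lie in a finite-dimensional subspace of $D$ independent of $W$ and $\theta$. Since $\partial\psi=0$, they have bounded rank on $W$. By Lemma 2.2(b), $\partial q=0$. By Lemma 5.2, $q=z\otimes1$. By Lemma 5.1, $\psi=z\otimes1$.

Finally, $e\mapsto[(z_i\otimes\lambda-\lambda\theta_i)\otimes e]$ has rank at most $C$. Lemma 2.2(c) gives the last assertion. ∎

## 6. Theorem 4.1 for $\mathrm{SL}_n$, case (I)

Put $h=\dim H_1(M)$. Let $\delta(n)$ be the generic, hence minimal, dimension of $H_1(M\otimes\operatorname{End}W)$ for $W\in X_n$. We have $\operatorname{End}W=\mathbb C\oplus\mathfrak{sl}(W)$, and rescaling the generators does not change this module. So for $\mathrm{SL}_n$ we must prove
$$\delta(n)=h\quad\text{for all large }n.\tag{6.1}$$

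Let $M$ be torsion-free. Fix $V$ of dimension $n$ with $H_1(M\otimes V^*)=0$ and with a homomorphism $M\to V$ that is injective on $P$ (Lemma 2.2(c)). Then $V'=V$, $\Lambda=V^*$, $Y=M\otimes V^*$ is a test datum, with $W_0=\mathbb C$.

Let $W\in X_m$ be large generic, let $u$ be generic, and form $E=W\oplus V$ as above. There are no nonzero cycles in $M\otimes\operatorname{Lin}(W,V)$ or $M\otimes\operatorname{Lin}(V,W)$. So a cycle in $M\otimes\operatorname{End}E$ is upper triangular and is determined by its diagonal $(\psi,\theta)$. By (5.3), $\Phi_{\psi,\theta}(u)=0$.

First apply Lemma 2.2(a) and Proposition 5.3 to the pairs $(0,\theta)$, which form a space of fixed dimension. They show that $\psi=0$ forces $\theta=0$. Hence $\delta(m+n)\le\delta(m)$ for large $m$, and $\delta$ is bounded.

The space of all pairs $(\psi,\theta)$ now has bounded dimension. The same two results show that $(\psi,\theta)=(z\otimes1,z\otimes1)$. So $\delta(m+n)=h$, proving (6.1).

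## 7. Theorem 4.1 for $\mathrm{SL}_n$, case (II)

Condition (II) also holds for $M^\vee$. The matrix $A$ is square, so $h=\dim\operatorname{Hom}(M,\mathbb C)$. If $h=0$, the trivial representation proves Theorem 4.1 for every $G$. Assume $h\ge1$.

### 7.1 A transfer operator

Call a module $E$ *acyclic* if $A$ and $A^*$ are invertible on it. Both $D$ and large generic $W$ are acyclic.

Let $E$ be acyclic, $u\in E^r$, $\phi\in\operatorname{Hom}(M,\mathbb C)$ and $\psi\in H_1(M\otimes\operatorname{End}E)$. Then $\phi$ lifts uniquely to $\eta=(\eta_E,\phi):M\to E_u$. Also $\psi$ extends uniquely to a cycle $\psi'=(\psi,\xi)$ in $M\otimes\operatorname{Lin}(E_u,E)$. The defining equations are
$$\eta_E(x_im)=x_i\big(\eta_E(m)+\phi(m)u_i\big),\qquad \partial\xi=\sum_ix_i(\psi_iu_i).\tag{7.1}$$
Using the contraction $(m\otimes f)\eta=f(\eta(m))$, define a linear operator on $E^r$ by
$$\Gamma_E(\phi,\psi)\,u=(\psi_i'\eta)_i=\big(\psi_i\eta_E+\phi(\xi_i)\big)_i .$$
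It is bilinear in $(\phi,\psi)$. Equations (7.1) are solved using $A^{-1}$ and $(A^*)^{-1}$, so $\Gamma_E$ depends regularly on acyclic $E\in X_n$.

For scalar $\psi=z\otimes1$ we write $\Gamma_E(\phi,z)$. For large generic $W$, the operator $\Gamma_W(\phi,z)$ is the evaluation of the matrix $\Gamma_D(\phi,z)\in\operatorname{Mat}_r(D)$.

**Lemma 7.1.** *The map $\Gamma_D:\operatorname{Hom}(M,\mathbb C)\otimes H_1(M)\to\operatorname{Mat}_r(D)$ is injective.*

*Proof.* Let $u\in R^r\subset D^r$ and reduce (7.1) modulo $R$. Then $\eta_D$ becomes a homomorphism $M\to\bar D$, and $\xi$ becomes a cycle in $M\otimes\bar D$. So $\eta_D(z_i)$ lies in a homomorphic image of $M$ in $\bar D$. By (C1), $\phi(\xi_i)$ lies in a homomorphic image of $M^\vee$. As $M$ and $M^\vee$ are nonisomorphic simple objects, the sums of images of these two kinds meet trivially.

Letting $u$ run through the standard basis gives a homomorphism $\bar\eta^\phi:M\to\bar D^r$, linear in $\phi$. If $\bar\eta^\phi=0$, then $\phi$ lifts to $R_u$ for every $u\in R^r$. By linearity and pushout it lifts to every extension of $\mathbb C$, in particular to $R\to\mathbb C$. Since $\operatorname{Hom}(M,R)=0$, this forces $\phi=0$.

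So for a basis $\phi_1,\dots,\phi_h$, the maps $\bar\eta^{\phi_j}$ are linearly independent. Since $M$ is simple with endomorphism ring $\mathbb C$, together they define an injection $M^h\to\bar D^r$.

Now suppose $\sum_j\Gamma_D(\phi_j,z^j)=0$. The first paragraph gives $\sum_j\bar\eta^{\phi_j}(z^j_i)=0$ for each $i$. Hence every $z^j$ is zero. ∎

### 7.2 Second-order deformation

Let $G$ be reductive, with a nondegenerate invariant form $\langle\,,\rangle$ on $\mathfrak g$. Suppose $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ is the eigenspace decomposition of $\operatorname{ad}\zeta$. Let $\rho_0:F\to G$ centralize $\zeta$, and assume $E=\mathfrak g_1$ is acyclic. Then so is $E^*=\mathfrak g_{-1}$. For $u\in\mathfrak g_1^r$ and $v\in\mathfrak g_{-1}^r$ put
$$\rho_t(x_i)=\rho_0(x_i)e^{tv_i}e^{tu_i}.$$

Expand $A(\operatorname{Ad}\rho_t)=A_0+tA_1+t^2A_2+\cdots$. The kernel and cokernel of $A_0$ lie in degree zero, and $A_1$ shifts degrees by $\pm1$. So the Schur complement on this kernel and cokernel is $t^2B+O(t^3)$, where
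$$B(\varphi,\psi)=\langle\varphi,(A_2-A_1A_0^{-1}A_1)\psi\rangle,\qquad\varphi\in\operatorname{Hom}(M,\mathfrak g_0),\quad\psi\in H_1(M\otimes\mathfrak g_0).$$
For generic $t$ it follows that
$$\dim H_1(M\otimes\mathfrak g_{\rho_t})\le\dim H_1(M\otimes\mathfrak g_0)-\operatorname{rank}B.\tag{7.2}$$
Replacing $M$ by $M^\vee$ transposes $A(\operatorname{Ad}\rho_t)$, and so transposes $B$.

We claim that for $\phi\in\operatorname{Hom}(M,\mathbb C)$,
$$B(\phi\zeta,\psi)=-\big\langle v,\ \Gamma_E(\phi,\operatorname{ad}\psi|_E)\,u\big\rangle.\tag{7.3}$$

The form $B$ is the second-order obstruction to deforming the cycle $\psi$, so we may compute it using $\partial$. Write $\psi$ also for its action on $E$. The first-order corrections $\xi^\pm$, of degrees $\pm1$, satisfy
$$\partial\xi^+=\sum x_i(\psi_iu_i),\qquad\partial\xi^-=-\sum x_i(v_i\psi_i).$$
Therefore
$$B(\phi\zeta,\psi)=\sum_i\big\langle\phi\zeta,\ [v_i,\xi_i^+]+[u_i,\xi_i^-]+[v_i,[u_i,\psi_i]]\big\rangle=-\sum_i\phi\big(v_i\xi^+_i-\xi_i^-u_i-v_i\psi_iu_i\big).$$
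By (7.1), $(x_ib)\eta_E=b\eta_E+\phi(bu_i)$ for $b\in M\otimes E^*$. Contracting the equation for $\xi^-$ with $\eta_E$ thus gives
$$\sum_i\phi(\xi_i^-u_i)=-\sum_i\big(v_i\psi_i\eta_E+\phi(v_i\psi_iu_i)\big).$$
Substituting this proves (7.3).

We also need a standard fact about quadrics.

**Lemma 7.2.** *Suppose every nontrivial linear combination of the quadratic forms $q_1,\dots,q_s$ has rank at least $2s+2$. Then they generate a prime ideal of height $s$, and $(q_1,\dots,q_s)$ is a submersion at some common zero.*

*Proof.* The Jacobian drops rank on the union of the radicals of the combinations. This union has codimension at least $s+3$. So the zero scheme is a complete intersection that is smooth in codimension one, hence normal. It is a cone, hence connected, hence integral. ∎

Choose bases $\phi_j$ of $\operatorname{Hom}(M,\mathbb C)$ and $z^l$ of $H_1(M)$. Consider the $h\times h$ matrix of quadratic forms in $(u,v)$
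$$a(u,v)=\big(B(\phi_j\zeta,\ z^l\otimes\zeta)\big)_{j,l}.\tag{7.4}$$

Take $G=\mathrm{GL}(W\oplus\mathbb C)$ and $\zeta=1_W\oplus0$, with $W\in X_m$ large generic. Then $\mathfrak g_1=W$ and $\mathfrak g_0=\operatorname{End}W\oplus\mathbb C$. By (7.3) and Lemmas 7.1 and 2.2(b), the entries of $a$ satisfy the hypothesis of Lemma 7.2. In particular $a$ is generically invertible. Inequality (7.2) becomes
$$\delta(m+1)\le\delta(m)+h-\operatorname{rank}B.\tag{7.5}$$
Generically $\operatorname{rank}B\ge h$, so **$\delta$ is bounded**.

### 7.3 The transfer operator detects all cycles

**Proposition 7.3.** *Fix $0\ne\phi\in\operatorname{Hom}(M,\mathbb C)$. For large generic $E$, the map $\psi\mapsto\Gamma_E(\phi,\psi)$ is injective on $H_1(M\otimes\operatorname{End}E)$.*

*Proof.* The condition is open among acyclic modules, so one example in each large dimension suffices.

*Step 1: auxiliary choices.* By Proposition 3.5, choose an extension $0\to\mathbb C\to W_0'\to W_0\to0$ with $W_0$ acyclic, such that every nonzero torsion submodule of $T=M\otimes W_0'$ contains $M$. Since $\operatorname{Ext}^1(M\otimes W_0,\mathbb C)=0$, the map $\phi$ extends to $\tilde\phi:T\to\mathbb C$. Its kernel $T_0$ is finitely generated and has no nonzero torsion submodule. So $T_0$ is torsion-free.

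Next choose a very general $V$ of large dimension and a generic $v\in V^r$, and put $V'=V_v$. Since $\operatorname{Ext}^j(T,V)=0$ for $j=0,1$, the map $\tilde\phi$ lifts uniquely to $\tilde\eta:T\to V'$. Put
$$\eta=\tilde\eta|_M,\qquad\Lambda=\eta(P)^\perp,\qquad Y=\ker\big(M\otimes V'^*\to\mathbb C,\ m\otimes\lambda\mapsto\lambda\eta(m)\big).$$
We may assume:

1. $V$ is acyclic, and $H_1(M\otimes W_0\otimes V^*)=0$.
2. Lemma 5.1 holds for $V$ with $C=\dim P$.
3. The map $z\mapsto\Gamma_V(\phi,z)v$ is injective on $H_1(M)$.
4. $Y$ is torsion-free.
5. $\tilde\eta$ is injective on $P\otimes W_0'$.

Item 3 follows from Lemmas 7.1 and 2.2(a,b). Item 4 follows from Proposition 3.5, since $Y$ does not contain $M$. Item 5 is an open condition on $v$. It holds for the pushout of $T$ along a homomorphism $T_0\to V$ that is injective on $T_0\cap(P\otimes W_0')$, and Lemma 2.2(c) supplies one.

*Step 2: this is a test datum.* We have $H_1(Y\otimes W_0)\subset H_1(M\otimes V'^*\otimes W_0)=0$.

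The map $\tilde\eta$ defines an invariant functional on $Y\otimes W_0'$ that vanishes on $Y\otimes\mathbb C$. It descends to $H_0(Y\otimes W_0)$. Let $0\ne p\in P\otimes W_0$, with lift $\tilde p\in P\otimes W_0'$. By item 5, $\tilde\eta(\tilde p)\notin\eta(P)$. So the functional is nonzero on $[p\otimes\lambda]$ for some $\lambda\in\Lambda$. This proves (5.2).

*Step 3: no solutions for generic $u$.* Let $W$ be large generic and let $u\in(\Lambda\otimes W)^r$ be generic. We claim that $\Phi_{\psi,\theta}(u)=0$ forces $\psi=0$ and $\theta=0$.

Since $\delta$ is bounded, Lemma 2.2(a) and Proposition 5.3 give $\psi=z\otimes1$ and $\lambda\theta_i=z_i\otimes\lambda$ for all $\lambda\in\Lambda$. The coefficients of the cycle $\theta|_V-z\otimes1_V$ therefore have image in $\eta(P)$. By item 2 this cycle is zero.

Thus $\theta$ is the unique extension of $z\otimes1_V$ to $V'$. Since $\theta_i\in Y\otimes V$, we have $\Gamma_V(\phi,z)v=(\theta_i\eta)_i=0$. By item 3, $z=0$. The claim follows.

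*Step 4: conclusion.* Form $E\subset E'$ from $W$ and $u$ as in Section 5. Then $E$ is acyclic, and $E'$ is an extension of $\mathbb C$ by $E$. The $u_i$ kill $\eta(P)$, and $P$ is presenting. So the lift of $\phi$ to $E'$ is $p\mapsto(0,\eta(p))$ on $P$.

Let $\Psi\in H_1(M\otimes\operatorname{End}E)$ satisfy $\Gamma_E(\phi,\Psi)=0$. Since $H_1(M\otimes\operatorname{Lin}(W,V))=0$, its extension to $E'$ has the form $\left(\begin{smallmatrix}\psi&\xi\\0&\theta\end{smallmatrix}\right)$. The hypothesis gives $\xi_i\eta=0$ and $\theta_i\eta=0$. That is, $\xi_i\in Y\otimes W$ and $\theta_i\in Y\otimes V$.

Equation (5.3) now gives $\Phi_{\psi,\theta}(u)=0$. By Step 3, $\psi=\theta=0$. Then $\xi$ is a cycle in $M\otimes V'^*\otimes W$, so $\xi=0$. ∎

### 7.4 The dimension drops

Return to $G=\mathrm{GL}(W\oplus\mathbb C)$ with $W\in X_m$ large generic, and suppose $\delta(m)>h$. We show that $\operatorname{rank}B>h$ for generic $(u,v)$. By (7.5) this gives $\delta(m+1)<\delta(m)$, and (6.1) follows.

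Choose nonscalar $\psi\in H_1(M\otimes\operatorname{End}W)$ and nonscalar $\varphi\in\operatorname{Hom}(M,\operatorname{End}W)$. Border the matrix $a$ by the column $b_j=B(\phi_j\zeta,\psi)$, the row $c_l=B(\varphi,z^l\otimes\zeta)$, and the corner $B(\varphi,\psi)$. Suppose the bordered determinant vanishes identically. Then
$$c\,\operatorname{adj}(a)\,b=0\quad\text{on } Z=\{(u,v):\det a=0\}.$$

The set $Z$ is irreducible. Indeed, by Lemma 7.2 the projective incidence variety $\{([\lambda],[u:v]):\lambda a=0\}$ has irreducible fibres of constant dimension over $\mathbb P^{h-1}$, and it maps onto $\mathbb P(Z)$.

On $Z$ the matrix $\operatorname{adj}(a)$ has rank at most one. So either $\operatorname{adj}(a)b$ or $c\operatorname{adj}(a)$ vanishes on all of $Z$.

Suppose $\operatorname{adj}(a)b$ vanishes. Let $Z_1\subset Z$ be the locus where the first row of $a$ is zero. By Lemma 7.2, that row generates the prime ideal of $Z_1$, and $a$ generically has rank $h-1$ on $Z_1$. There only the first column of $\operatorname{adj}(a)$ is nonzero, so $b_1$ vanishes on $Z_1$.

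Being quadratic, $b_1$ is a constant linear combination of the entries of the first row. By (7.3), this says $\Gamma_W(\phi_1,\psi-z\otimes1)=0$ for some $z\in H_1(M)$. That contradicts Proposition 7.3.

If $c\operatorname{adj}(a)$ vanishes, the same argument applies to $M^\vee$, whose form is the transpose of $B$. This proves (6.1) in case (II).

## 8. Orthogonal and symplectic groups

**Lemma 8.1.** *A matrix over $\mathbb Q[F]$ that is injective over $D$ is injective on $W\otimes W$ for large generic $W$.*

*Proof.* Let $p$ be an odd prime. Let $N$ run through a chain of normal subgroups of $p$-power index $n$ with trivial intersection. For a character $\chi:N\to\mathbb C^\times$ put $W_\chi=\operatorname{Ind}_N^F\chi$.

The matrix is injective on $\ell^2(F)$, because $D$ is the Linnell division ring [Li]. By Lück's approximation theorem [Lu], its kernel on $W_1=\mathbb C[F/N]$ has dimension $o(n)$. Fix $N$ for which this dimension is less than $n$.

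The group $F/[N,N]$ is torsion-free [Hi] and virtually abelian. So its group algebra is a domain [FS]. At the generic character, $W_\chi$ is the division ring of fractions of this domain. The kernel is a right vector space over that division ring, so its generic dimension is divisible by $n$. By semicontinuity it is zero.

Now $W_\chi\otimes W_\chi=\bigoplus_{g\in F/N}W_{\chi\chi^g}$. Since $g$ has odd order, $\chi\mapsto\chi\chi^g$ is an isogeny of the character torus. So the matrix is injective on $W_\chi\otimes W_\chi$ for generic $\chi$.

This proves the assertion in dimensions $n_1=3^a$ and $n_2=5^b$, for some large $a,b$. The matrix is also injective on the tensor product of two independent generic representations of these dimensions: specialize one of them to the trivial action. Taking direct sums gives every sufficiently large dimension. ∎

Let $G$ be $\mathrm{Sp}(W\oplus W^*)$ or $\mathrm{SO}(W\oplus W^*)$, and let $\rho_0$ be given by a large generic $W$. Then $\mathfrak g$ is graded as in Section 7.2, with $\mathfrak g_0=\operatorname{End}W$ and $\mathfrak g_1=S^2W$ or $\bigwedge^2W$. By Lemma 8.1, $H_1(M\otimes\mathfrak g_{\pm1})=0$. By (6.1), $H_1(M\otimes\mathfrak g_0)=H_1(M)\otimes\zeta$.

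For a constant $C$, consider the following open condition on a module $E$.

* In case (I): $H_1(M\otimes E)=0$, and for each $0\ne z\in H_1(M)$ the map $E^r\to H_0(M\otimes E)$, $u\mapsto\sum[z_i\otimes u_i]$, has rank $>C$.
* In case (II): $E$ is acyclic, and every nontrivial combination of the $\Gamma_E(\phi_j,z^l)$ has rank $>C$.

It holds for large generic $E$, by Lemmas 2.2 and 7.1. So it holds for $W_1\otimes W_2$ with $W_1,W_2$ large generic, as one sees by specializing $W_2$ to the trivial action. For $W=W_1\oplus W_2$, this module is a direct summand of $\mathfrak g_1$, and Lemma 8.1 handles the other summands. Hence the condition holds for $E=\mathfrak g_1$ when $W$ is large generic.

In case (I), put $\rho(x_i)=\rho_0(x_i)e^{u_i}$ with $u\in\mathfrak g_1^r$ generic. A cycle in $M\otimes\mathfrak g_\rho$ has zero component in degree $-1$. Its degree-zero component is then some $z\otimes\zeta$, and its degree-one component $\xi$ satisfies $\partial\xi=\sum x_i(z_i\otimes u_i)$. Lemma 2.2(a) gives $z=0$, and then $\xi=0$.

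In case (II), Lemma 7.2 shows that the matrix (7.4) is generically invertible. Then (7.2) gives $H_1(M\otimes\mathfrak g_{\rho_t})=0$.

Finally, $\mathfrak{so}_{2n+1}=\mathfrak{so}_{2n}\oplus\mathbb C^{2n}$ as $\mathrm{SO}_{2n}$-modules. For each summand, the vanishing of $H_1(M\otimes-)$ is a nonempty open condition on $\operatorname{Hom}(F,\mathrm{SO}_{2n})$; for the second summand use $W\oplus W^*$. So both vanish generically.

Every simple group of large rank is classical, and the statement of Theorem 4.1 is invariant under isogeny. This completes the proofs of Theorems 4.1, 1.2 and 1.1. ∎

## 9. Consequences and an example

**Corollary 9.1.** *Let $g_1,\dots,g_r$ be independent Haar-random elements of a compact connected simple Lie group of sufficiently large rank. The joint law of $w_1(g),\dots,w_k(g)$ is absolutely continuous if $w$ is unobstructed, and singular otherwise. It is decidable which case occurs.*

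*Proof.* The compact group is Zariski-dense in its complexification. So a dominant word map is a submersion almost everywhere on it, while a nondominant one has null image. To decide, search in parallel for an obstruction and for a rational point of some $\mathrm{SL}_n^r$ at which the differential is surjective. By Theorem 1.2 exactly one search terminates. ∎

Bou-Rabee and Larsen asked whether their hypothesis on $w_1$ can be weakened, in particular to $w_1=f(x_1,\dots,x_j)f(x_{j+1},\dots,x_{2j})$. The next corollary answers this in large rank whenever $f\ne1$ is not a proper power. Its hypothesis says that $w_1$ has primitivity rank at least three, and primitivity rank is additive for words in disjoint letters [Pu].

**Corollary 9.2.** *Suppose $w_1\neq1$ is primitive in every subgroup of rank at most two containing it. Then $(w_1,w_2)$ is dominant in large rank if and only if $w_2\notin\langle w_1,sw_1s^{-1}\rangle$ for all $s\in F$.*

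*Proof.* Suppose $w_1\in L=\langle a,tat^{-1}\rangle$. It suffices to show that $L$ is generated by $w_1$ and a conjugate of $w_1$. This is clear if $a,t$ commute.

Otherwise $w_1$ is primitive in $\langle a,t\rangle$ with $t$-exponent zero. By Nielsen's theorem it is conjugate there to $a^{\pm1}$. The normal closure of $a$ in $\langle a,t\rangle$ is free on the elements $t^jat^{-j}$, and it retracts onto $L$. So $w_1$ is conjugate within $L$ to $a^{\pm1}$ or $ta^{\pm1}t^{-1}$, as required. ∎

**Example 9.3 (small rank).** Take $w_1=x^2yxy^{-1}$ and $w_2=x^2y^{-1}xy$. By Cayley–Hamilton they have the same trace on $\mathrm{SL}_2$, so the pair is not dominant there.

The pair is nevertheless unobstructed. Suppose $H=\langle w_1,w_2\rangle\le L=\langle a,tat^{-1}\rangle$. Abelianizing shows that $L$ lies in the normal closure $N$ of $x$. Since $H$ is a rank-two free factor of $N$, we get $H=L$. In $N^{\rm ab}=\mathbb Z[y^{\pm1}]$, the span of $2+y$ and $2+y^{-1}$ would then have a basis $\alpha,y^j\alpha$ with $j>0$. Comparing extreme degrees makes $\alpha$ an integer multiple of $2+y^{-1}$, and $y^j\alpha$ an integer multiple of $2+y$. This is impossible.
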